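\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\gpj}{\textsc{gpj}}
\newcommand{\hop}{\textsc{hop}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\defect}{defect}
\DeclareMathOperator{\find}{find}
\DeclareMathOperator{\poly}{poly}

\title{Depth Lower Bounds for Decoder-Only Transformers\\
and a Related Bound for Dynamic Data Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the width that a decoder-only transformer with $L$ layers needs on
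inputs of $n$ tokens. The strongest unconditional bound we know of, due to
Chen, Peng and Wu, is $n^{2^{-O(L)}}$, and it says nothing beyond depth
$O(\log\log n)$. Our first result is a lower bound of
$\Omega(n^{1/(2L^2)}/L^5)$ for an explicit pointer jumping task, valid even on
average. Polylogarithmic width can therefore require depth
$\Omega(\sqrt{\log n/\log\log n})$ on a task that two bidirectional layers
solve.

Our second result concerns the $k$-hop induction heads task. For every fixed
$k$, a decoder of subpolynomial width needs more than $\log_2 k$ layers, which
is within one layer of the known upper bound. Our third result is a polynomial
cell-probe lower bound for dynamic data structures whose queries have any
fixed number of rounds of adaptivity and whose updates are fully adaptive.

The proofs replace each layer of pointers by a small family of layers that
covers almost all edges. This resembles an idea that Brody and Chakrabarti
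used for upper bounds, and relies on a repetition argument of Viola and
Wigderson.
\end{abstract}

\section{Introduction}

A transformer computes in a small number of parallel layers, and it is natural
to ask how much width is needed to make up for a lack of depth. For one layer,
communication complexity gives good answers~\cite{SHT23,PNP24,SHT24b}. For
several layers, most known limitations rest on unproved hypotheses about
threshold circuits~\cite{MS23} or massively parallel
computation~\cite{SHT24a}. An exception is the \emph{decoder-only}
architecture, used by most language models, in which a token attends only to
itself and to earlier tokens. Chen, Peng and Wu~\cite{CPW24} showed that this
restriction makes unconditional lower bounds possible. We ask how strong such
bounds can be.

We use the following model. A \emph{decoder} of depth $L$ and width $B$ reads
$n$ tokens. Position $i$ starts in a state $x_i^0\in\bits^B$ that depends only
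on $i$ and the $i$th token. Layer $\ell\in[L]$ computes new $B$-bit states
\begin{equation}\label{eq:layer}
  x_i^\ell ~=~ G_\ell\Bigl(i,\; x_i^{\ell-1},\;
  \bigoplus_{j\le i}\phi_\ell\bigl(i,j,x_i^{\ell-1},x_j^{\ell-1}\bigr)\Bigr).
\end{equation}
Here $\phi_\ell$ takes values in a set of size at most $2^B$ that carries an
associative operation $\oplus$, and the terms are combined in order of
increasing $j$. The functions $G_\ell$ and $\phi_\ell$ are arbitrary. The output
is a function of $x_n^L$. In a \emph{bidirectional} transformer, $j$ ranges
over all of $[n]$.

This covers the usual finite-precision transformer with $H$ heads of dimension
$d$. Suppose that states, values $v_j$ and exponentiated attention scores
$w_{ij}$ are kept in $p$-bit fixed point. Each head contributes
$(w_{ij},w_{ij}v_j)$ to $\phi_\ell$, and $\oplus$ is exact addition. The
division in the softmax, the residual connection and the feed-forward network
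are all part of $G_\ell$. Hence
\[
  B = O\bigl(Hd\,(p+\log n)\bigr),
\]
with logarithms to base $2$ here and below. Hard attention is covered too, by
keeping the largest score together with the number and the sum of the values
that attain it. Our lower bounds hold for every choice of weights and
positional encodings.

\subsection{Composition Problems and Previous Results}\label{sec:prev}

We consider two ways of asking a decoder to follow pointers. In both, the input
lists $k$ tables in the order $z_k,\ldots,z_1$. A walk starts at the last token
and looks up one entry of $z_1$, then one of $z_2$, and so on, each entry
helping to determine the next address.

In \emph{guided pointer jumping}, $\gpj_k$, the last token also supplies part
of each address. Earlier tokens cannot see it, which hinders them from
composing the tables in advance. This task, defined in
Section~\ref{sec:prelim}, is a tree-shaped version of the sequential function
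composition task of Chen, Peng and Wu~\cite{CPW24}. They proved that a decoder
of depth $L$ that solves their task on all inputs needs $Hdp>n^{2^{-4L}}$. This
was the first unconditional bound for several layers, and it is the strongest
known to us. It becomes trivial once $L$ is of order $\log\log n$, which leaves
the following question.

\begin{ques}\label{q:poly}
Is there an explicit task on which decoders of depth $L$ need width
$n^{1/\poly(L)}$? In particular, can polylogarithmic width force depth
$(\log n)^{\Omega(1)}$?
\end{ques}

The second task is the \emph{$k$-hop induction heads} task of Sanford, Hsu and
Telgarsky~\cite{SHT24a}. Given a string $X$ of length $n$ over an alphabet of
size at most $n$, let $\find(i)$ be the largest $j\le i$ with $X_{j-1}=X_i$.
The desired output is $\hop_k(X):=X_{\find^k(n)}$. Here the tables can be
composed in advance, and they show that $\lfloor\log k\rfloor+2$ layers of
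constant dimension suffice. They also prove an $\Omega(\log k)$ depth bound for
$k=n^{\Omega(1)}$, assuming the one-versus-two-cycles conjecture.
Unconditionally, they show that one layer of small width does not suffice for
$k=1$~\cite{SHT24b}.

\begin{ques}\label{q:hop}
Can one prove, with no hypothesis, that narrow decoders for $\hop_k$ need depth
growing like $\log k$?
\end{ques}

Depth has a counterpart in dynamic data structures, namely the number of rounds
in which a query probes memory. The best cell-probe lower bounds for
unrestricted data structures are polylogarithmic; see, e.g.,
Larsen~\cite{Lar12}. Brody and Larsen~\cite{BL15} proved polynomial bounds for
queries with a single round. Ko and Weinstein~\cite{KW20} proved a polynomial
bound for P\u{a}tra\c{s}cu's multiphase problem~\cite{Pat10}, under a
restriction on how a query alternates between cells from different phases. We
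know of no earlier polynomial bound that covers all data structures with
two-round queries.

\subsection{Our Results}

Our first result answers Question~\ref{q:poly}. Unlike the bound
of~\cite{CPW24}, it tolerates errors.

\begin{thm}\label{thm:main}
Let $L\ge1$ and $n\ge2^{2L^2+1}$. There is an explicit Boolean task
$\gpj_{L+1}$, on $n$ tokens of $O(\log n)$ bits each, such that every decoder
of depth at most $L$ that is correct on two thirds of the instances has width
\[
  \Omega\bigl(n^{1/(2L^2)}/L^5\bigr).
\]
The task is solved exactly by a softmax decoder of depth $L+1$ and width
$O(\log^2n)$, and by a bidirectional softmax transformer of depth $2$ and width
$O(L\log^2n)$.
\end{thm}

Taking $L=\lfloor\sqrt{\log n/(2(c+3)\log\log n)}\rfloor$ gives the following.

\begin{cor}\label{cor:depth}
For every constant $c>0$, there is an explicit task on which decoders of width
$\log^cn$ need depth $\Omega(\sqrt{\log n/\log\log n})$, while two
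bidirectional layers of width $O(\log^3 n)$ suffice.
\end{cor}

The lower bound also applies to a decoder of depth $L'$ that generates $T$
tokens of ``chain of thought'' before it answers, provided $(T+1)L'\le L$.

Our second result answers Question~\ref{q:hop} for every fixed $k$, and for
$k$ up to a small multiple of $\sqrt{\log n/\log\log n}$.

\begin{thm}\label{thm:hop}
Let $k\ge2$. There is a distribution on strings of length $n$ on which every
decoder of depth at most $\log k$ that computes $\hop_k$ with probability at
least $2/3$ has width at least $n^{1/(k-1)}/k^{O(k)}$.
\end{thm}

For fixed $k$ and width $n^{o(1)}$, the depth needed for $\hop_k$ is thus
$\lfloor\log k\rfloor+1$ or $\lfloor\log k\rfloor+2$.

Our third result concerns the dynamic version of $\gpj_{L+1}$. An update
changes one table entry, and a query supplies the last token.

\begin{thm}\label{thm:ds}
Let $L$ and $n$ be as in Theorem~\ref{thm:main}. Consider a cell-probe data
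structure for dynamic $\gpj_{L+1}$ with word size $w$, worst-case update time
$t_u$, worst-case query time $t_q$ and error at most $1/3$. If its queries use
at most $L$ rounds, then
\[
  (t_u+t_q)\,w ~=~ \Omega\bigl(n^{1/(2L^2)}/L^4\bigr).
\]
\end{thm}

With $L+1$ rounds, plain arrays achieve $t_u=1$ and $t_q=L+1$.

The plan of the proofs resembles the number-on-the-forehead protocol of Brody
and Chakrabarti~\cite{BC08} for pointer jumping. They replace a layer of
pointers by a small covering family, run a given protocol as a black box on
each member, account separately for what is left uncovered, and repeat this
layer by layer. We do the same with a supposed decoder as the black box. The
outcome is a description of the last table that is too short to exist.

Our covering families are found differently from theirs. We resample a layer
conditioned on what has been said so far, which is an information-theoretic
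form of the argument of Viola and Wigderson~\cite{VW09} for tree pointer
jumping. (Their theorem was recently applied to hybrid sequence models by
Eitan, Yehudai and Maron~\cite{EYM26}.) That theorem cannot simply be quoted
here, for two reasons. The tokens of a table jointly receive more information
than the table contains, and the last token is too short to be resampled. Our
contribution is a way to handle both. The split into blocks of decreasing size,
and the reduction to a communication game, follow~\cite{CPW24}. Such blocks go
back to the chronogram method of Fredman and Saks~\cite{FS89}.

\subsection{Organization}

Section~\ref{sec:gpj} sets up notation, proves the covering lemma and a lower
bound for a communication game, and derives Theorem~\ref{thm:main}.
Sections~\ref{sec:hop} and~\ref{sec:ds} prove Theorems~\ref{thm:hop}
and~\ref{thm:ds}.

\section{A Lower Bound for Guided Pointer Jumping}\label{sec:gpj}

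\subsection{Preliminaries, Notation and Overall Plan}\label{sec:prelim}

Fix integers $k,g\ge2$. Put $m:=g^{k-1}$, and $Q_j:=g^{k+1-j}$ for
$2\le j\le k$. The sets of \emph{addresses} are a singleton $D_1$ and
\[
  D_{j+1} ~:=~ D_j\times[m]\times[Q_{j+1}]\qquad(1\le j<k).
\]
Let $n_j:=|D_j|$. An instance of $\gpj_k$ consists of tables $z_j:D_j\to[m]$
for $j<k$, a table $z_k:D_k\to\bits$, and a \emph{query} $q=(q_2,\ldots,q_k)$
with $q_j\in[Q_j]$. Let $a_1$ be the element of $D_1$, and let
\[
  a_{j+1} ~:=~ \bigl(a_j,\;z_j(a_j),\;q_{j+1}\bigr).
\]
The answer is $z_k(a_k)$. We write $z_{\ge j}$ for $(z_j,\ldots,z_k)$, and
similarly $z_{>j}$ and $z_{<j}$.

With $k=L+1$, we have $n_k=g^{L^2+L(L+1)/2}\le g^{2L^2}$ and
$1+\sum_jn_j\le2n_k$. To obtain a task on $n$ tokens, take
\begin{equation}\label{eq:g}
  g ~:=~ \bigl\lfloor(n/2)^{1/(2L^2)}\bigr\rfloor ~\ge~ \max\{2,\;n^{1/(2L^2)}/4\}.
\end{equation}
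The input consists of constant padding tokens, then $z_k,\ldots,z_1$ with one
token per entry, and finally one token holding $q$. We call the tokens of $z_j$
\emph{block $j$}.

The lower bound is proved for the following game, a relaxation of the
autoregressive communication model of~\cite{CPW24}.

\begin{defn}\label{def:causal}
A \emph{causal protocol} of bandwidth $b\ge1$ has $k$ servers. Server $j$ holds
$z_j$ and a \emph{summary} $\sigma_j$, which is a string of $bn_j$ bits
depending arbitrarily on $z_{\ge j}$ and on nothing else. In each round, every
server simultaneously announces $b$ bits. The message of server $j$ is a
function of $z_j$, $\sigma_j$, $q$ and all messages of earlier rounds. The
output is a function of $q$ and the messages.
\end{defn}

\begin{thm}\label{thm:causal}
On a uniformly random instance of $\gpj_k$, a causal protocol with bandwidth
$b$ and at most $k-1$ rounds is correct with probability at most
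$\frac12+4k(b/g)^{1/4}$.
\end{thm}

For a distribution $p$ on a finite set, let $\delta(p)$ be its total variation
distance from the uniform distribution on that set. All random variables take
finitely many values, and mutual information is measured in bits. We use four
standard facts; see~\cite{CT06}.

\begin{fact}\label{fact:info}
\begin{enumerate}
\item[(a)] If $U_1,\ldots,U_r$ are independent conditioned on $(X,W)$, then
  $I(U_1,\ldots,U_r;X\mid W)\le\sum_hI(U_h;X\mid W)$.
\item[(b)] If $S$ is a string of $t$ bits, then $I(U,S;X)\le I(U;X)+t$.
\item[(c)] If $Z$ is a uniformly random table with domain $D$ and
  $I(Z;U)\le c$, then
  \[
    \E_U\,\frac1{|D|}\sum_{a\in D}
    \delta\bigl(\text{law of $Z(a)$ given $U$}\bigr) ~\le~ \sqrt{c/|D|}.
  \]
\item[(d)] If $p$ is a distribution on $D$ and each $e_a$ is a distribution on
  $[m]$, then the distribution $p'(a,i):=p(a)e_a(i)$ satisfies
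  $\delta(p')\le\delta(p)+\frac1{|D|}\sum_a\delta(e_a)$.
\end{enumerate}
\end{fact}

Part (c) follows from $\sum_aI(Z(a);U)\le I(Z;U)$, Pinsker's inequality and
concavity of the square root. For part (d), first replace $p$ by the uniform
distribution, which moves $p'$ by $\delta(p)$.

To see the plan, take $k=2$ and a one-round protocol that never errs. Fix
$z_2$, and run the protocol for all $g$ values of the pointer $z_1(a_1)$ and
all $g$ values of $q_2$. The summary $\sigma_1$ does not depend on $q_2$, and
the message of server~$2$ does not depend on $z_1$. So $2gb$ bits determine all
$g^2$ outputs, and these make up the whole of $z_2$. Hence $b\ge g/2$. This is
the familiar count for simultaneous messages~\cite{BGKL03}.

With more rounds we can no longer vary $z_j$ freely, because the messages of
earlier rounds depend on it. We shall instead find a small family of tables
that are all consistent with those messages and that still use almost every
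edge. One message from the servers beyond $j$ then serves every table in the
family, and one summary serves every value of $q_{j+1}$.

\subsection{Covering One Table}

\begin{defn}
Let $Z^1,\ldots,Z^r:D\to[m]$ be tables. For $a\in D$, let $e_a$ be the
distribution of $Z^h(a)$ for a uniformly random $h\in[r]$. The \emph{defect} of
the family is $\frac1{|D|}\sum_a\delta(e_a)$.
\end{defn}

A family of small defect covers almost every edge $(a,i)$, and does so almost
evenly.

\begin{lem}\label{lem:cover}
Let $Z:D\to[m]$ be a uniformly random table, let $Y$ be independent of $Z$, and
let $\cU$ satisfy $I(\cU;Z,Y)\le c$. Given $(\cU,Y)$, draw $Z^1,\ldots,Z^r$
independently from the conditional law of $Z$. Then
\begin{enumerate}
\item[(i)] each triple $(\cU,Z^h,Y)$ has the same law as $(\cU,Z,Y)$;
\item[(ii)] $I(\cU,Z^1,\ldots,Z^r;Y)\le rc$;
\item[(iii)] $\E\defect(Z^1,\ldots,Z^r)\le\sqrt{c/|D|}+\sqrt{m/r}$.
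\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds by construction. By the chain rule, Fact~\ref{fact:info}(a) and
part (i),
\[
  I(\cU,Z^1,\ldots,Z^r;Y) ~\le~ I(\cU;Y)+r\,I(Z;Y\mid\cU) ~\le~ r\,I(\cU,Z;Y).
\]
As $Z$ and $Y$ are independent,
$I(\cU,Z;Y)=I(\cU;Y\mid Z)\le I(\cU;Z,Y)\le c$. This proves (ii).

In the same way, $I(Z;\cU,Y)=I(Z;\cU\mid Y)\le c$. Let $\pi_a$ be the law of
$Z(a)$ given $(\cU,Y)$. By Fact~\ref{fact:info}(c), the expected average of
$\delta(\pi_a)$ over $a$ is at most $\sqrt{c/|D|}$. Given $(\cU,Y)$, the
distribution $e_a$ is the empirical distribution of $r$ independent samples
from $\pi_a$. Each $e_a(i)$ therefore has mean $\pi_a(i)$ and variance at most
$\pi_a(i)/r$. The expected distance between $e_a$ and $\pi_a$ is at most
$\frac12\sum_i\sqrt{\pi_a(i)/r}\le\sqrt{m/r}$. The triangle inequality gives
(iii).
\end{proof}

Once every pointer table has been covered, the next lemma finishes the
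argument.

\begin{lem}\label{lem:predict}
Let $x:D\to\bits$ be uniformly random, and let $I(\cW;x)\le\varepsilon|D|$.
Suppose that $\cW$ determines a list of pairs
$(a^\rho,\beta^\rho)\in D\times\bits$, for $\rho\in[R]$. Let $p$ be the
empirical distribution of the $a^\rho$, and suppose $\E\delta(p)\le\tau$. Then,
for an independent uniform $\rho$,
\[
  \Pr[\beta^\rho=x(a^\rho)] ~\le~ \tfrac12+\tau+\sqrt\varepsilon.
\]
\end{lem}

\begin{proof}
Condition on $\cW$, and let $\Delta_a\in[0,\frac12]$ be the distance of the
conditional law of $x(a)$ from uniform. Any guess of $x(a)$ that is determined
by $\cW$ and $\rho$ succeeds with probability at most $\frac12+\Delta_a$. So
the conditional success probability is at most
\[
  \tfrac12+\sum_ap(a)\Delta_a ~\le~
  \tfrac12+\delta(p)+\frac1{|D|}\sum_a\Delta_a.
\]
Take expectations and apply Fact~\ref{fact:info}(c).
\end{proof}

\subsection{Covering All the Tables}

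Fix a causal protocol of bandwidth $b$. We may assume that it has exactly $k-1$
rounds. For $j\in[k]$, the \emph{$j$th view} of an execution is
\[
  V_j ~:=~ \bigl(q,\;z_1,\ldots,z_{j-1},\;\sigma_1,\ldots,\sigma_{j-1},\;
  \text{all messages of rounds }1,\ldots,j-1\bigr).
\]
It determines $a_j$, which we call the address of the view. The last view $V_k$
also determines the output.

Let $j<k$. The round-$j$ messages of servers $j+1,\ldots,k$ form a string of at
most $kb$ bits. These servers hold only functions of $z_{>j}$, so this string
has the form $A_j(V_j,z_{>j})$. The round-$j$ messages of servers $1,\ldots,j$
are determined by $V_j$, $z_j$ and $\sigma_j$. Hence there is a function
$\Phi_j$ such that, in every execution,
\begin{equation}\label{eq:view}
  V_{j+1} ~=~ \Phi_j\bigl(V_j,\;z_j,\;\sigma_j(z_j,z_{>j}),\;A_j(V_j,z_{>j})\bigr).
\end{equation}

The next lemma builds a long list of views that carries little information
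about the remaining tables.

\begin{lem}\label{lem:ensemble}
Let $\lambda\ge k$ be an integer with $3\lambda^2b\le g$. Let $j\in[k]$, and
fix any values of $q_{j+1},\ldots,q_k$. There is a random list
$\cW=(V^1,\ldots,V^{R_j})$ of $R_j:=\lambda^{j-1}n_j$ views, jointly
distributed with a uniformly random $z_{\ge j}$, such that the following hold.
\begin{enumerate}
\item[(A)] For an independent uniform $\rho\in[R_j]$, the pair
  $(V^\rho,z_{\ge j})$ has the law of $(V_j,z_{\ge j})$ in an execution where
  all tables and $q_2,\ldots,q_j$ are uniformly random.
\item[(B)] $I(\cW;z_{\ge j})\le n_j/(\lambda g^{k-j})$.
\item[(C)] The empirical distribution $p$ of the addresses of the views
  satisfies $\E\delta(p)\le2(j-1)/\sqrt\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $j$. For $j=1$, the view $V_1=q$ is a constant and $D_1$ is
a singleton, so $\cW=(q)$ works.

Suppose that the lemma holds for some $j<k$, and fix $q_{j+2},\ldots,q_k$.
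Write
\[
  Z:=z_j,\qquad Y:=z_{>j},\qquad Q:=Q_{j+1}=g^{k-j},\qquad r:=\lambda m.
\]
For each $u\in[Q]$, the induction hypothesis with $q_{j+1}=u$ provides a list
$\cW_u=(V^{u,\rho})_{\rho\in[R_j]}$. Sample these $Q$ lists independently
conditioned on one uniformly random pair $(Z,Y)$, and let
$\cU:=(\cW_u)_{u\in[Q]}$. By Fact~\ref{fact:info}(a) and (B),
\begin{equation}\label{eq:replicas}
  I(\cU;Z,Y) ~\le~ Q\cdot\frac{n_j}{\lambda g^{k-j}} ~=~ \frac{n_j}\lambda.
\end{equation}
Let $Z^1,\ldots,Z^r$ be the tables given by Lemma~\ref{lem:cover}. The new list
$\cW'$ consists of the views
\begin{equation}\label{eq:newviews}
  \Phi_j\bigl(V^{u,\rho},\;Z^h,\;\sigma_j(Z^h,Y),\;A_j(V^{u,\rho},Y)\bigr),
  \qquad (u,\rho,h)\in[Q]\times[R_j]\times[r].
\end{equation}
There are $QR_j\lambda m=\lambda^jn_{j+1}=R_{j+1}$ of them. We check the three
properties for $\cW'$ and $Y$.

\medskip\noindent\emph{Property (A).}
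Let $(u,\rho,h)$ be uniform. By Lemma~\ref{lem:cover}(i), the triple
$(V^{u,\rho},Z^h,Y)$ has the same law as $(V^{u,\rho},Z,Y)$. By the induction
hypothesis, this is the law of $(V_j,z_j,z_{>j})$ in an execution where
$q_{j+1}$ is also uniform. Now apply~\eqref{eq:view}.

\medskip\noindent\emph{Property (B).}
In~\eqref{eq:newviews}, the summary does not depend on $(u,\rho)$, and the
string $A_j$ does not depend on $h$. So $\cW'$ is determined by $\cU$, the
tables $Z^h$, a total of $r$ summaries, and $QR_j$ strings of at most $kb$
bits. By Lemma~\ref{lem:cover}(ii), Fact~\ref{fact:info}(b)
and~\eqref{eq:replicas},
\[
  I(\cW';Y) ~\le~ r\,\frac{n_j}\lambda+rbn_j+QR_jkb.
\]
Since $\lambda\le g$, we have $QR_j=g^{k-j}\lambda^{j-1}n_j\le mn_j$. Therefore
\[
  I(\cW';Y) ~\le~ mn_j(1+\lambda b+kb) ~\le~ 3\lambda b\,mn_j
  ~\le~ \frac g\lambda\,mn_j ~=~ \frac{n_{j+1}}{\lambda g^{k-j-1}}.
\]

\medskip\noindent\emph{Property (C).}
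If $V^{u,\rho}$ has address $a$, then the view in~\eqref{eq:newviews} has
address $(a,Z^h(a),u)$. Let $p_u$ be the address distribution of $\cW_u$. The
new address distribution is $p'(a,i,u)=p_u(a)e_a(i)/Q$. Applying
Fact~\ref{fact:info}(d) for each $u$ gives
\[
  \delta(p') ~\le~ \frac1Q\sum_u\delta(p_u)+\defect(Z^1,\ldots,Z^r).
\]
By Lemma~\ref{lem:cover}(iii) and~\eqref{eq:replicas}, the expected defect is
at most $2/\sqrt\lambda$. Hence $\E\delta(p')\le2j/\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:causal}]
If $g<3bk^2$, then the claimed bound exceeds $1$. Otherwise
$\lambda:=\lfloor\sqrt{g/(3b)}\rfloor$ is at least $k$, and we may apply
Lemma~\ref{lem:ensemble} with $j=k$. No part of $q$ is then fixed. Each view in
the list determines an address and an output. By (A), the success probability
of the protocol equals the probability that the output of a random view in the
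list agrees with $z_k$ at its address. By (B), (C) and
Lemma~\ref{lem:predict}, this is at most $\frac12+(2k-1)/\sqrt\lambda$.
Finally, $\lambda\ge\frac12\sqrt{g/(3b)}$ gives
$2k/\sqrt\lambda\le4k(b/g)^{1/4}$.
\end{proof}

In particular, success probability $2/3$ requires
\begin{equation}\label{eq:bandwidth}
  b ~\ge~ g/(24k)^4.
\end{equation}

\subsection{From Protocols to Decoders}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=L+1$, and take a decoder of depth at most $L$ and width $B$. Let
$\sigma_j$ list the states with which the tokens of block $j$ enter each layer.
It has at most $LBn_j$ bits. Since tokens attend only backwards, it depends
only on $z_{\ge j}$.

We simulate layer $\ell$ at the last position in round $\ell$. Inductively,
$x_n^{\ell-1}$ is determined by $q$ and the earlier messages. Server $j$
announces
\[
  \bigoplus_{i\,\in\,\text{block }j}
  \phi_\ell\bigl(n,i,x_n^{\ell-1},x_i^{\ell-1}\bigr),
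\]
which takes $B$ bits. The padding tokens have constant states, so their
contribution is determined by $x_n^{\ell-1}$, and so is that of the last token.
By associativity and~\eqref{eq:layer}, the messages determine $x_n^\ell$. This
is a causal protocol with at most $k-1$ rounds and bandwidth $LB$. The lower
bound follows from~\eqref{eq:g} and~\eqref{eq:bandwidth}.

For the upper bounds, note that a softmax head can copy the token at any
visible position $t$ that the attending token has computed. Give position $i$
the score $-p$ times the Hamming distance between the binary expansions of $i$
and $t$. This score is an inner product of vectors of dimension $O(\log n)$.
The weight of $t$ is $1$. Every other weight is below $2^{-p}$ and is truncated
to $0$. Precision $p=O(\log n)$ suffices, so one head costs width
$O(\log^2n)$.

A decoder of depth $k$ lets the last token look up $z_j(a_j)$ in layer $j$. For
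the bidirectional transformer, observe that an address $a\in D_k$ names one
entry in each of $z_1,\ldots,z_{k-1}$. In the first layer, the token holding
$z_k(a)$ uses $k$ heads to copy these entries and the query, and so learns
whether $a=a_k$. In the second layer, the last token gives score $0$ to the
unique such token and $-p$ to all others, and copies the answer.
\end{proof}

The same simulation handles chain of thought. Suppose that a decoder of depth
$L'$ appends $T$ tokens, each a function of the final state of the preceding
position. We simulate the query token and the appended tokens one after
another, using $L'$ rounds for each. Their states are determined by $q$ and the
messages, so no server needs to supply their contributions to one another. The
summaries are as before, and there are $(T+1)L'$ rounds in all.

\section{Induction Heads: A Lower Bound}\label{sec:hop}

Without a guiding query, the tables can be composed by doubling. We show that
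each layer can do no more than double the number of tables composed. Since the
summaries of Definition~\ref{def:causal} would give away the answer, we must
now follow the states of all blocks layer by layer.

In this section, $m:=\lfloor(n/4)^{1/(k-1)}\rfloor$. We may assume $m\ge2$, as
Theorem~\ref{thm:hop} is trivial otherwise. Let $D_j:=[m]^{j-1}$, and choose
tables $z_j:D_j\to[m]$ for $j<k$ and $z_k:D_k\to\bits$ uniformly at random. Let
$a_1$ be the empty string, and $a_{j+1}:=(a_j,z_j(a_j))$.

The alphabet consists of the addresses, the two bits and a padding symbol.
Block $j$ contains two consecutive tokens for each $a\in D_j$. The first, the
\emph{key}, is $a$. The second, the \emph{value}, is $(a,z_j(a))$ if $j<k$ and
the bit $z_k(a)$ if $j=k$. Block $0$ is the single token $a_1$. The string $X$
consists of padding followed by blocks $k,\ldots,1,0$. The blocks occupy at
most $4m^{k-1}\le n$ positions.

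Each symbol $a_j$ occurs exactly twice, first as a key in block $j$ and then in
block $j-1$. From the second occurrence, $\find$ leads to the value that
follows the first. Hence $\hop_k(X)=z_k(a_k)$.

Fix a decoder of depth $L\le\log k$ and width $B$. Let $S_{i,\ell}$ be the list
of states of block $i$ after layer $\ell$. For $i\ge0$ and $0\le\ell<L$ with
$t:=i+2^\ell\le k-1$, define $F_{i,\ell}$ as follows. For each token of block
$i$, it records the part of the aggregate in layer $\ell+1$ that comes from the
padding and from blocks $k,\ldots,t+1$. We call $t$ the \emph{stage} of
$F_{i,\ell}$. Note the following.
\begin{itemize}
\item $F_{i,\ell}$ has $B$ bits for each token of block $i$.
\item $F_{i,\ell}$ is a function of $S_{i,\ell}$ and $z_{>t}$.
\item As a function of the input, $F_{i,\ell}$ does not depend on $z_{<i}$.
\item At most $L$ of these strings have any given stage.
\end{itemize}
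For $t\in[k]$, define the view $V_t$ to consist of $z_{<t}$ and all
$F_{i,\ell}$ of stage less than $t$. It determines the address $a_t$ and all
earlier views.

\begin{lem}\label{lem:doubling}
If $0\le\ell\le L$ and $i+2^\ell\le k$, then $V_{i+2^\ell}$ determines
$S_{i,\ell}$.
\end{lem}

\begin{proof}
We use induction on $\ell$. The list $S_{0,0}$ is constant. For $i\ge1$, the
list $S_{i,0}$ is determined by $z_i$, which is part of $V_{i+1}$.

Now let $\ell<L$ and $i+2^{\ell+1}\le k$, and put $t=i+2^\ell$.
By~\eqref{eq:layer}, $S_{i,\ell+1}$ is determined by $F_{i,\ell}$ and the lists
$S_{i',\ell}$ with $i\le i'\le t$. The string $F_{i,\ell}$ has stage
$t<i+2^{\ell+1}$. Each $S_{i',\ell}$ is determined by $V_{i'+2^\ell}$, and
$i'+2^\ell\le i+2^{\ell+1}$. So $V_{i+2^{\ell+1}}$ determines all of them.
\end{proof}

The lemma has two consequences. Since $2^L\le k$, the view $V_k$ determines
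$S_{0,L}$ and hence the output. Also, every string of stage $t$ is a function
of $V_t$ and $z_{>t}$.

\begin{proof}[Proof of Theorem~\ref{thm:hop}]
Put $\lambda:=(20k)^2$ and $r:=\lambda m$. Suppose that
\begin{equation}\label{eq:narrow}
  2LBk\lambda^{k-1} ~\le~ m.
\end{equation}
We show that the decoder succeeds with probability at most $0.6$. This proves
the theorem, since a successful decoder must then violate~\eqref{eq:narrow}.

For $t=1,\ldots,k$, we construct random tables $Z_i^h$, for $i<t$ and
$h\in[r]$, jointly distributed with $z_{\ge t}$. For $\bh\in[r]^{t-1}$, write
\[
  z^{\bh}:=\bigl(Z_1^{h_1},\ldots,Z_{t-1}^{h_{t-1}},z_t,\ldots,z_k\bigr),
  \qquad
  \cW_t:=\bigl(V_t(z^{\bh})\bigr)_{\bh\in[r]^{t-1}}.
\]
Note that $\cW_t$ determines all the tables $Z_i^h$. We maintain three
properties.
\begin{enumerate}
\item[(A)] Each $z^{\bh}$ is a uniformly random instance.
\item[(B)] $I(\cW_t;z_{\ge t})\le c_t:=2LB(t-1)r^{t-2}$.
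\item[(C)] The address distribution $p_t$ of the views in $\cW_t$ satisfies
  $\E\delta(p_t)\le2(t-1)/\sqrt\lambda$.
\end{enumerate}
These are trivial for $t=1$. By~\eqref{eq:narrow}, $c_t\le|D_t|/\lambda$ for
all $t\le k$.

To pass from $t$ to $t+1$, apply Lemma~\ref{lem:cover} with $\cU=\cW_t$,
$Z=z_t$ and $Y=z_{>t}$. Call the resulting tables $Z_t^1,\ldots,Z_t^r$.
Property (A) for $t+1$ follows from part (i) of that lemma. Property (C)
follows from part (iii) and Fact~\ref{fact:info}(d), because
$p_{t+1}(a,i)=p_t(a)e_a(i)$.

We turn to (B). The statement that $\cW_t$ lists the views $V_t(z^{\bh})$ is a
property of the triple $(\cW_t,z_t,Y)$ that holds with probability $1$. By part
(i), it still holds when $z_t$ is replaced by $Z_t^h$. That is,
\[
  V_t\bigl(z^{(\bh,h)}\bigr)=V_t\bigl(z^{\bh}\bigr)
  \qquad\text{for all }\bh\in[r]^{t-1},\;h\in[r].
\]
A string $F_{i,\ell}$ of stage $t$ is a function of $V_t$ and $Y$. It therefore
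has the same value on $z^{(\bh,h)}$ as on $z^{\bh}$.

If $i\ge1$, this value depends on $\bh$ only through $h_i,\ldots,h_{t-1}$.
Block $i$ has $2m^{i-1}$ tokens, so all the values can be written in
$2m^{i-1}B\,r^{t-i}\le2Br^{t-1}$ bits. If $i=0$, they can be written in
$Br^{t-1}$ bits. Thus $\cW_{t+1}$ is determined by $\cW_t$, the tables $Z_t^h$
and $2LBr^{t-1}$ further bits. By part (ii) of the lemma and
Fact~\ref{fact:info}(b),
\[
  I(\cW_{t+1};Y) ~\le~ rc_t+2LBr^{t-1} ~=~ c_{t+1}.
\]

Finally, each view in $\cW_k$ determines an address and an output. By (A), each
of these outputs is correct with exactly the success probability of the
decoder. Lemma~\ref{lem:predict} bounds this probability by
$\frac12+2k/\sqrt\lambda=0.6$.
\end{proof}

\section{Dynamic Data Structures: A Lower Bound}\label{sec:ds}

We return to the tables and parameters of Section~\ref{sec:prelim}. In dynamic
$\gpj_k$, all entries start with fixed default values. An update sets one
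entry, and a query $q$ asks for $z_k(a_k)$. Memory cells have $w$-bit contents
and $w$-bit addresses. A query uses $L$ \emph{rounds} if it reads memory in $L$
batches, where the cells in each batch are determined by $q$ and the contents
read in earlier batches. Updates may be fully adaptive.

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Let $k=L+1$. Given a uniformly random instance, write all entries of $z_k$ in a
fixed order, then those of $z_{k-1}$, and so on down to $z_1$. Then ask the
query $q$. By averaging, we may fix the random coins of the data structure so
that the answer is correct with probability at least $2/3$.

Let $\sigma_j$ record, in order, the address and new content of every cell
written while $z_j$ is being entered. It depends only on $z_{\ge j}$, and it
can be encoded in $n_jt_u(2w+1)$ bits.

Each batch of probes is simulated by one round. Inductively, the cells in the
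batch are determined by $q$ and the earlier messages. For each such cell,
server $j$ announces whether it occurs in $\sigma_j$ and, if so, the last
content recorded there. This takes at most $t_q(w+1)$ bits. The current content
of a cell is the one reported by the server of smallest index that reports it.
If no server does, the cell has its fixed initial content.

This is a causal protocol with at most $k-1$ rounds and bandwidth
$(t_u+t_q)(2w+1)$. The theorem follows from~\eqref{eq:g}
and~\eqref{eq:bandwidth}.
\end{proof}

\section{Concluding Remarks}

We have shown that decoders of depth $L$ can need width $n^{1/\poly(L)}$, that
$k$ hops need about $\log k$ layers, and that any fixed number of rounds of
adaptivity leaves an explicit dynamic problem polynomially hard. The causal
mask is essential to the first result, as the two-layer bidirectional solution
shows. We prove nothing about bidirectional transformers.

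We do not know whether the exponent $1/(2L^2)$ can be raised to $\Omega(1/L)$.
The loss enters at~\eqref{eq:replicas}. The $Q_{j+1}$ lists that share the cost
of a summary must together reveal little about $z_j$, and this forces the
ranges $Q_j$ to decrease geometrically. Removing the loss would improve the
depth in Corollary~\ref{cor:depth} to $\Omega(\log n/\log\log n)$.
Theorem~\ref{thm:hop} is also limited to small $k$. For $k=n^{\Omega(1)}$, it
remains open to prove the $\Omega(\log k)$ bound of~\cite{SHT24a} without a
hypothesis.

\end{document}
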